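\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\rev}{rev}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\varepsilon}

\title{Sample-Based Matroid Prophet Inequalities by Price Adjustment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fu, Lu, Tang, Wu, Wu, and Zhang proved that $O_\eps(\log^4 n)$ samples per
distribution give a $(1/4-\eps)$-competitive prophet inequality on every
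$n$-element matroid, even against an almighty adversary. We give a short proof
of their theorem. Our algorithm tries out a vector of prices on one sample at a
time. It lowers the price of each item that is still available at the end of
the trial and raises all other prices. The analysis is a telescoping sum, and
the only matroid theory it needs is the greedy algorithm.

The proof gives more than the theorem asks for: ratio $1/2-\eps$ from
$O(\eps^{-2}\log(r/\eps))$ samples, where $r$ is the rank. One further paragraph
gives a $(1/4-\eps)$-selectable online contention resolution scheme from
$O_\eps(\log r)$ samples, matching the known lower bound.
\end{abstract}

\section{Introduction}

A prophet inequality compares an online algorithm, which sees independent
random values one at a time and must keep or drop each on the spot, with a
prophet who sees them all beforehand. When only one item may be kept, the
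algorithm can secure half of the prophet's expected value, and no larger
fraction is possible in general~\cite{KS77}. Kleinberg and Weinberg~\cite{KW12}
showed that the same is true when the kept items must be independent in a
matroid. Both results assume that the distributions are known. Azar, Kleinberg,
and Weinberg~\cite{AKW14} asked what can be done with only a few samples from
each.

For general matroids, the first constant ratio from polylogarithmically many
samples is due to Fu, Lu, Tang, Wu, Wu, and Zhang~\cite{FLT24}. They achieve
$1/4-\eps$ with $O_\eps(\log^4 n)$ samples. Their guarantee holds against the
\emph{almighty adversary}, who orders the items after seeing the values, the
samples, and the algorithm's coins. We know of two proofs of the theorem at this
strength.
\begin{itemize}
\item The original proof has two parts. The first reduces the problem to an
online contention resolution scheme (OCRS), using estimated quantiles and a
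weighted basis exchange lemma. The second learns the chain decomposition
of~\cite{FSZ16} from samples, using a sandwiching argument and randomized
cutoffs to cope with adaptive estimates.
\item Feldman, Svensson, and Zenklusen~\cite{FSZ26} keep the reduction and build
the chain by a randomly truncated iteration. This lowers the number of samples
to $O_\eps(\log n+\log r\cdot\log^2\log r)$, where $r$ is the rank.
\end{itemize}
Two recent single-sample results each give up one part of the statement.
\begin{itemize}
\item Abdi, Banihashem, Hajiaghayi, Huang, Mittal, and Singla~\cite{ABHHMS26}
obtain ratio $1/2$ by a short exchangeability argument. It requires an arrival
order that is independent of the values, samples, and coins. In that model their
result is stronger than ours.
\item OpenAI~\cite{OAI26} handles the almighty adversary, with ratio $2^{-310}$.
\end{itemize}

In this work, we prove the full theorem of~\cite{FLT24} directly. The proof does
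not pass through an OCRS, and it uses no quantile estimates, exchange lemmas, or
concentration inequalities. It rests on one identity
(Lemma~\ref{lem:identity}), which relates the revenue of a trial sale to the
change in the most expensive basis after a price update. The complete argument
is in Sections~\ref{sec:fixed}--\ref{sec:proof}. It also improves the ratio to
$1/2-\eps$ and the number of samples to $O_\eps(\log r)$.

The same identity reproves the second theorem of~\cite{FLT24}, on sample-based
OCRSs, and removes the factor $\log^2\log r$ from the bound of~\cite{FSZ26}.
This is done in Section~\ref{sec:ocrs}.

\subsection{Further Related Works}

Several of our ingredients are borrowed. The online rule, greedy selection
within each layer of a chain, is that of Feldman, Svensson, and
Zenklusen~\cite{FSZ16}. Kalantarzadeh and Pashkovich~\cite{KP26} combine it with
one fixed threshold per layer and reach ratio $1/2$ for known distributions.
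Theirs is the closest mechanism to ours, but they compute the layers by a
density decomposition. Also for known distributions, Abdi, Banihashem,
Hajiaghayi, and Mittal~\cite{ABHM26} obtain the optimal ratio against the
almighty adversary.

Aiming for availability $1/2$ is the idea behind the median rule of
Samuel-Cahn~\cite{SC84}, and splitting value into revenue and utility is
standard~\cite{KW12,FGL15}. Our update is a t\^atonnement with multiplicative
steps, as in the multiplicative weights method~\cite{AHK12}. Returning a random
iterate is the usual online-to-batch conversion~\cite{CCG04}. What we believe to
be new is letting the adjusted prices define the chain, together with the
analysis that this permits.

\section{Preliminaries}

For a vector $w$ and a set $S$, we write $w(S)=\sum_{e\in S}w_e$. We also write
$z^+=\max\{z,0\}$ and $S-e=S\setminus\{e\}$.

\paragraph{Matroids.}
We fix a matroid on a ground set $U$ of $n$ items, with rank $r\ge1$. Loops can
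never be selected, so we assume there are none. For $w\in\mathbb R_{\ge0}^U$,
let $\OPT(w)$ be the largest weight $w(I)$ of an independent set $I$. In
particular, $w_e\le\OPT(w)$ for all $e$.

The \emph{greedy algorithm} scans a list of $U$ and takes each item that is not
spanned by the earlier ones. It takes exactly $\rank(P)$ items from each prefix
$P$ of the list. If $w$ is non-increasing along the list, its output has weight
$\OPT(w)$~\cite{Edm71}.

\paragraph{Prophet Inequalities.}
The values $v=(v_e)_{e\in U}$ are independent and nonnegative, with finite means
and unknown distributions. Point masses are allowed. A \emph{sample} is an
independent copy of $v$. The algorithm is given the matroid and its samples. It
then sees the items and their values one at a time, and irrevocably builds an
independent set $\ALG$. It is \emph{$c$-competitive} if
$\E[v(\ALG)]\ge c\,\E[\OPT(v)]$. Throughout, the adversary is almighty: the
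arrival order may depend on all the randomness in the experiment.

\paragraph{Online Contention Resolution Schemes.}
Here $x$ is an unknown convex combination of indicator vectors of independent
sets, and each item $e$ is \emph{active} independently with probability $x_e$. A
sample is an independent copy of the active set. An OCRS learns whether each
item is active when it arrives, and irrevocably selects an independent set of
active items. It is \emph{$c$-selectable} if each item, conditioned on being
active, is selected with probability at least $c$.

\section{Matroid Prophet Inequalities from Samples}

This section proves the following theorem. Since $r\le n$, it contains the main
theorem of~\cite{FLT24}.

\begin{theorem}\label{thm:prophet}
For every matroid of rank $r$ and every $\eps\in(0,1/2)$, there is a
$(1/2-\eps)$-competitive algorithm against the almighty adversary that uses
$O(\eps^{-2}\log(r/\eps))$ samples.
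\end{theorem}

\subsection{Overview of the Proof}

For a single item, Samuel-Cahn posts a price at which the sale happens with
probability $1/2$. One can search for this price by trial and error: raise it
after a sample on which there is a sale, and lower it otherwise. If the price
stays within a bounded range, about half of the trials must end without a sale.

We do the same for each item of a matroid, giving priority to items with higher
prices. Two facts then suffice. First, prices stay in a bounded range, so every
item is available in about half of the trials. Second, a potential function
shows that the revenue of the trials pays for the available items of any fixed
independent set. Applied to the prophet's set, these facts give half of the
prophet's value.

The two obstacles identified in~\cite{FLT24} do not come up. We estimate
nothing, so we need no concentration. Each trial uses a fresh sample, so it does
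not matter that the prices were chosen adaptively.

\subsection{Selling at Fixed Prices}\label{sec:fixed}

Fix prices $p\in\mathbb R_{\ge0}^U$ and a set $R\subseteq U$ of active items. For
a price $\theta$, let
\[
U_{>\theta}=\{e\in U: p_e>\theta\},\qquad R_\theta=\{e\in R:p_e=\theta\}.
\]

\paragraph{Selling Rule.}
Accept an arriving active item of price $\theta$ unless it is spanned by
$U_{>\theta}$ together with the previously accepted items of price $\theta$.

\medskip
Define the set of \emph{free} items and the \emph{revenue} by
\begin{align*}
F(p,R)&=\{e\in U: e\notin\Span(U_{>p_e}\cup R_{p_e})\},\\
\rev(p,R)&=\sum_\theta\theta\,\rho_\theta,\qquad\text{where }
\rho_\theta=\rank(U_{>\theta}\cup R_\theta)-\rank(U_{>\theta}).
\end{align*}
Neither depends on the arrival order. No active item is free, and
$F(p,R)\subseteq F(p,R-e)$ for all $e$.

\begin{observation}\label{obs:rule}
In every arrival order, the accepted set $A$ is independent, satisfies
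$p(A)=\rev(p,R)$, and contains each $e\in R$ with $e\in F(p,R-e)$.
\end{observation}

\begin{proof}
List $A$ by decreasing price, breaking ties by arrival time. No item is spanned
by its predecessors, so $A$ is independent. At price $\theta$, the rule acts as
the greedy algorithm on a list that begins with $U_{>\theta}$ and continues with
$R_\theta$, so it accepts $\rho_\theta$ items. The last claim holds because the
items accepted before $e$ belong to $R-e$.
\end{proof}

\subsection{Learning Prices with Samples}\label{sec:learn}

Fix $\eps\in(0,1/2)$. Algorithm~\ref{alg:learn} adjusts the prices over $T$
rounds. We abbreviate $\rev_t=\rev(p^t,R_t)$.

\begin{algorithm}[H]
\caption{Price adjustment, with starting price $\delta\ge0$}\label{alg:learn}
$p^1_e\gets\delta$ for all $e\in U$\;
\For{$t=1,\dots,T$}{
  Obtain an active set $R_t$ from a fresh sample, and let $F_t\gets F(p^t,R_t)$\;
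  $p^{t+1}_e\gets(1-\eps)\,p^t_e$ for $e\in F_t$, and
  $p^{t+1}_e\gets(1+\eps)\,p^t_e$ for $e\notin F_t$\;
}
\Return{$p^\tau$, where $\tau$ is drawn uniformly from $\{1,\dots,T\}$}
\end{algorithm}

We record two facts that hold for arbitrary sets $R_t$. First, suppose
$\delta>0$ and item $e$ is free in $f_e$ rounds. Since
$\ln(1\pm\eps)\ge\pm\eps-\eps^2$, we have
$\ln(p_e^{T+1}/\delta)\ge\eps(T-2f_e)-\eps^2T$. That is,
\begin{equation}\label{eq:count}
\frac{f_e}{T}\ \ge\ \frac12-\frac\eps2-\frac{\ln(p^{T+1}_e/\delta)}{2\eps T}.
\end{equation}
The second fact is the key identity.

\begin{lemma}\label{lem:identity}
In every round, $\OPT(p^{t+1})=(1-\eps)\OPT(p^t)+2\eps\rev_t$.
\end{lemma}

\begin{proof}
Every price in round $t$ has the form $\delta(1+\eps)^a(1-\eps)^{t-1-a}$ for an
integer $a$. Two distinct prices therefore differ by a factor of at least
$(1+\eps)/(1-\eps)$, and the update cannot reverse their order. List the items
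by decreasing $p^t$, putting the free items last within each price. Both $p^t$
and $p^{t+1}$ are non-increasing along this list, so its greedy basis $G$ is
optimal for both.

Take $p=p^t$ and $R=R_t$. The non-free items of price $\theta$ directly follow
$U_{>\theta}$ in the list. They include $R_\theta$ and are spanned by
$U_{>\theta}\cup R_\theta$, so $G$ contains exactly $\rho_\theta$ of them. Hence
$p^t(G\setminus F_t)=\rev_t$, and the lemma follows from
$p^{t+1}(G)=(1-\eps)\,p^t(G)+2\eps\,p^t(G\setminus F_t)$.
\end{proof}

\paragraph{The Algorithm.}
Let $K=\lfloor1/\eps\rfloor$ and $T=\lceil\eps^{-2}\ln(2r^2/\eps)\rceil\ge\eps^{-2}$.
Draw $K$ samples, and let $\mu$ be the largest value that appears in them. Run
Algorithm~\ref{alg:learn} with $\delta=\eps\mu/r$ on $T$ further samples
$v^1,\dots,v^T$, using $R_t=\{e:v^t_e>p^t_e\}$. Finally, apply the selling rule
with prices $p^\tau$ to the real items, where $e$ is active if $v_e>p^\tau_e$.

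\begin{lemma}\label{lem:free}
Every item $e$ satisfies $\Pr[e\in F_\tau]\ge\frac12-\frac32\eps$.
\end{lemma}

\begin{proof}
Call round $t$ \emph{exceptional} if some entry of $v^t$ exceeds $\mu$, and let
$N$ be the number of such rounds. By symmetry among $K+1$ samples, each round is
exceptional with probability at most $1/(K+1)\le\eps$. So $\E[N]\le\eps T$, and
it suffices to show that
\begin{equation}\label{eq:free}
f_e/T\ \ge\ 1/2-\eps-N/(2T).
\end{equation}
If $\mu=0$, all prices are zero and all items are free in every round that is
not exceptional. Then $f_e\ge T-N$, which implies~\eqref{eq:free}.

Now let $\mu>0$. In a round that is not exceptional, active items have price
below $\mu$, so $\rev_t\le r\mu$. By Lemma~\ref{lem:identity}, the quantity
$\max\{\OPT(p^t),2r\mu\}$ does not increase in such a round. It starts at
$2r\mu$ and grows by a factor of at most $1+\eps$ in any round. Hence
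$p^{T+1}_e\le2r\mu(1+\eps)^N$, and so $\ln(p^{T+1}_e/\delta)\le\eps^2T+\eps N$.
Substituting into~\eqref{eq:count} gives~\eqref{eq:free}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:prophet}}\label{sec:proof}

Let $I$ be the prophet's set, an independent set determined by $v$ with
$v(I)=\OPT(v)$. The pair $(v,I)$ is independent of the samples and of $\tau$.

\paragraph{Comparing the real run with round $\tau$.}
Condition on $\tau$ and $p=p^\tau$, and let $R=\{e:v_e>p_e\}$ be the real active
set. By Observation~\ref{obs:rule}, in every arrival order,
\begin{equation}\label{eq:pointwise}
v(\ALG)\ \ge\ \rev(p,R)+\sum_{e\in U}(v_e-p_e)^+\cdot\mathbf 1[e\in F(p,R-e)].
\end{equation}
The prices $p^t$ were fixed before $v^t$ was read. Under our conditioning, $v$
and $v^\tau$ are therefore independent and identically distributed, and $R$ has
the same law as $R_\tau$. The event $e\in F(p,R-e)$ is independent of $v_e$, and
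it is at least as likely as $e\in F_\tau$, which is also independent of $v_e$.
Taking expectations, and then keeping only the items of $I$, we get
\begin{align}
\E[v(\ALG)]
&\ge\E\Big[\rev_\tau+\sum_{e\in F_\tau}(v_e-p^\tau_e)^+\Big]\notag\\
&\ge\E\big[v(I\cap F_\tau)\big]+\E\big[\rev_\tau-p^\tau(I\cap F_\tau)\big].
\label{eq:split}
\end{align}
By Lemma~\ref{lem:free} and independence, the first term of~\eqref{eq:split} is
at least $(\frac12-\frac32\eps)\,\E[\OPT(v)]$.

\paragraph{The second term telescopes.}
Let $\Phi_t=\OPT(p^t)+p^t(I)\ge0$. The update rule gives
$p^{t+1}(I)=(1+\eps)\,p^t(I)-2\eps\,p^t(I\cap F_t)$. Adding
Lemma~\ref{lem:identity} and using $p^t(I)\le\OPT(p^t)$, we obtain
\[
\Phi_{t+1}-\Phi_t\ \le\ 2\eps\,\big(\rev_t-p^t(I\cap F_t)\big).
\]
Since $\Phi_1\le2r\delta=2\eps\mu$, averaging over $t$ shows that the second
term of~\eqref{eq:split} is at least $-\E[\mu]/T$. Also $\mu$ is at most the sum
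of the optima of $K$ samples, so
\[
\E[\mu]/T\ \le\ (K/T)\,\E[\OPT(v)]\ \le\ \eps\,\E[\OPT(v)].
\]

Altogether, $\E[v(\ALG)]\ge(\frac12-\frac52\eps)\,\E[\OPT(v)]$, and we have used
$K+T=O(\eps^{-2}\log(r/\eps))$ samples. Running the algorithm with $\eps/3$ in
place of $\eps$ proves the theorem. \qed

\begin{remark}[Adversary and running time]
The arrival order enters the proof only in~\eqref{eq:pointwise}, whose
right-hand side does not depend on it. This is why the adversary may be
almighty. Each round of learning needs one sort and $n$ span tests, so with an
independence oracle the algorithm runs in time polynomial in $n$ and $1/\eps$.
\end{remark}

\section{Matroid OCRS from Samples}\label{sec:ocrs}

Theorem~\ref{thm:prophet} did not need an OCRS, but Algorithm~\ref{alg:learn}
also provides one. The prices now serve only as priorities. The logarithmic
number of samples cannot be improved: Fu et al.~\cite[Appendix~C]{FLT24},
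building on~\cite{FLT22}, show that constant selectability requires
$\Omega(\log n)$ samples.

\begin{theorem}\label{thm:ocrs}
For every matroid of rank $r$ and every $\eps\in(0,1/2)$, there is a
$(1/4-\eps)$-selectable OCRS against the almighty adversary that uses
$T=\lceil\eps^{-2}\ln(2r)\rceil$ samples.
\end{theorem}

\begin{proof}
As in~\cite{FSZ16}, discard each active item independently with probability
$1/2$, both in the samples and in the real run. Let $R_1,\dots,R_T$ and $R$ be
the surviving sets. Run Algorithm~\ref{alg:learn} with $\delta=1$, and apply the
selling rule to $R$ with prices $p^\tau$.

Since $R_t$ is independent of $p^t$, and $x$ is a convex combination of
independent sets,
\[
\E[\rev_t\mid p^t]\ \le\ \E[p^t(R_t)\mid p^t]\ =\ \tfrac12\sum_{e\in U}p^t_ex_e
\ \le\ \tfrac12\OPT(p^t).
\]
By Lemma~\ref{lem:identity}, $\E[\OPT(p^t)]$ is non-increasing in $t$. Thus
$\E[p_e^{T+1}]\le\OPT(p^1)=r$, and Jensen's inequality gives
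$\E[\ln p^{T+1}_e]\le\ln r\le\eps^2T$. By~\eqref{eq:count},
$\Pr[e\in F_\tau]\ge\frac12-\eps$.

The event $e\in F(p^\tau,R-e)$ is at least as likely as $e\in F_\tau$, and it is
independent of whether $e$ is active and whether it survives. By
Observation~\ref{obs:rule}, an active $e$ is therefore selected with probability
at least $\frac12(\frac12-\eps)$, however the arrival order is chosen.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHHMS26}
H.~Abdi, K.~Banihashem, M.~Hajiaghayi, Z.~Huang, D.~Mittal, and S.~Singla.
As easy as rank one: Optimal algorithms for matroid secretary and single-sample
matroid prophet. arXiv:2611.08869, 2026.

\bibitem{ABHM26}
H.~Abdi, K.~Banihashem, M.~Hajiaghayi, and D.~Mittal.
Optimal matroid prophets against almighty adversaries and delegation.
arXiv:2611.30933, 2026.

\bibitem{AHK12}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: A meta-algorithm and applications.
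\emph{Theory of Computing} 8:121--164, 2012.

\bibitem{AKW14}
P.~D. Azar, R.~Kleinberg, and S.~M. Weinberg.
Prophet inequalities with limited information. In \emph{SODA}, 2014.

\bibitem{CCG04}
N.~Cesa-Bianchi, A.~Conconi, and C.~Gentile.
On the generalization ability of on-line learning algorithms.
\emph{IEEE Transactions on Information Theory} 50(9):2050--2057, 2004.

\bibitem{Edm71}
J.~Edmonds. Matroids and the greedy algorithm.
\emph{Mathematical Programming} 1:127--136, 1971.

\bibitem{FGL15}
M.~Feldman, N.~Gravin, and B.~Lucier.
Combinatorial auctions via posted prices. In \emph{SODA}, 2015.

\bibitem{FSZ16}
M.~Feldman, O.~Svensson, and R.~Zenklusen.
Online contention resolution schemes. In \emph{SODA}, 2016.

\bibitem{FSZ26}
M.~Feldman, O.~Svensson, and R.~Zenklusen.
Nearly tight sample complexity for matroid online contention resolution.
In \emph{SODA}, 2026. arXiv:2507.09507.

\bibitem{FLT22}
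H.~Fu, P.~Lu, Z.~G. Tang, A.~Turkieltaub, H.~Wu, J.~Wu, and Q.~Zhang.
Oblivious online contention resolution schemes. In \emph{SOSA}, 2022.

\bibitem{FLT24}
H.~Fu, P.~Lu, Z.~G. Tang, H.~Wu, J.~Wu, and Q.~Zhang.
Sample-based matroid prophet inequalities. In \emph{EC}, 2024. arXiv:2406.12799.

\bibitem{KP26}
S.~Kalantarzadeh and K.~Pashkovich.
Simple and almost non-adaptive $\frac12$-approximation for matroid prophet
inequalities. arXiv:2607.20269, 2026.

\bibitem{KW12}
R.~Kleinberg and S.~M. Weinberg.
Matroid prophet inequalities. In \emph{STOC}, 2012.

\bibitem{KS77}
U.~Krengel and L.~Sucheston. Semiamarts and finite values.
\emph{Bulletin of the American Mathematical Society} 83(4):745--747, 1977.

\bibitem{OAI26}
OpenAI. One sample suffices for matroid prophet inequalities against an almighty
adversary. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{SC84}
E.~Samuel-Cahn.
Comparison of threshold stop rules and maximum for independent nonnegative
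random variables. \emph{Annals of Probability} 12(4):1213--1216, 1984.

\end{thebibliography}

\end{document}
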